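\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\ep{\varepsilon}
\def\vp{\varphi}
\def\II{\mathcal I}
\def\K{\mathcal K}
\def\LL{\mathcal L}
\def\X{\mathcal X}
\def\Id{\mathrm{Id}}

\begin{document}
\title[Every path is followed at the optimal speed]{Instability of a priori unstable Hamiltonian systems: every path is followed at the optimal speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study time-periodic perturbations, of size $\ep$, of a system of $d$ rotators and $n$ pendula, with $d$ and $n$ arbitrary. We impose one condition on the Melnikov potential and show that it is open and dense in the smooth and analytic categories.

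If the rotators have twist, every path $\gamma:\R\to\R^d$ with small Lipschitz constant in a compact set of actions, whatever resonances it meets, is followed for all times by the actions of an orbit:
\[
|I(t)-\gamma(\ep t/|\log\ep|)|\le \ep^{1/2}|\log\ep|^{3d+42}.
\]
Neither the order of the speed nor the exponent $1/2$ can be improved.

Without twist, finite paths are followed at the same speed, with an error tending to zero, provided that the resonances are thin. This covers multiple resonances that cannot be contoured. With no assumption on the rotators the statement is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the motion of the actions $I$ in the systems
\begin{equation}\label{model}
H=h(I)+\sum_{j=1}^n P_j(p_j,q_j)+\ep Q(I,\vp,p,q,t;\ep),\qquad
P_j=\pm\Big(\frac{p_j^2}{2}+V_j(q_j)\Big),
\end{equation}
where $I\in\II\subset\R^d$, $\vp\in\T^d$ and $t\in\T=\R/\Z$.

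Delshams, de la Llave and Seara \cite{DLS16} proved that any two values of the actions can be joined, up to a small error, by an orbit of \eqref{model}. They assume that $Dh$ is a diffeomorphism and that $Q$ is a trigonometric polynomial in $(\vp,t)$. They also need non-degeneracy conditions on the Melnikov potential and on the averaged systems at resonances. Their orbits follow finite paths that keep a fixed distance from certain multiple resonances, and the time is not estimated.

The expected picture is a conjecture from \cite{AKN06}, which we take in the form given in \cite{DT18}: (A) diffusion occurs for an open and dense set of perturbations; (B) it occurs along any curve in action space; (C) it can have speed of order $\ep/|\log\ep|$. Treschev proved it for $d=n=1$ \cite{Tre04}, and for $n=1$ away from strong resonances \cite{Tre12}. Davletshin and Treschev \cite{DT18} completed the case of \emph{one} pendulum under the twist condition. They follow, with error $\ep^{1/(8d)}$, finite curves that avoid multiple strong resonances and cross the simple ones transversally. Other curves are followed with a fixed error.

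For several pendula there are results for $d=1$ \cite{GL06,CY09,DZ24}. For arbitrary $d$, the mechanism of \cite{GLS20} gives a drift for generic analytic $Q$, of a size depending on $Q$ and with no bound on the time \cite{CL22}. We know of no time estimate across resonances when $d,n\ge2$. The recent preprint \cite{Gul26} concerns autonomous a priori stable systems and does not estimate times.

In this paper we prove (A), (B) and (C) for \eqref{model}, for all $d$ and $n$. The perturbation need not be a trigonometric polynomial, and nothing is assumed about its behavior at resonances. The results go beyond the conjecture in two directions, both of which appear to be new even for $n=1$.
\begin{itemize}
\item With twist, we follow infinite paths, with their prescribed time parameterization. They may pass through multiple resonances or run along resonances, and the error has the optimal exponent (Theorem~\ref{main}).
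\item For finite paths, twist can be replaced by a much weaker condition on the measure of the resonant zones (Theorem~\ref{notwist}).
\end{itemize}

We use neither KAM tori nor normal forms at resonances. A shadowing lemma reduces \eqref{model} to a control problem on the normally hyperbolic manifold. Once in every time interval of order $|\log\ep|$ we may apply a scattering map \cite{DLS06,DLS08}, which changes $I$ by $O(\ep)$. The difficulty is that, near a resonance, the inner flow is stronger than this control by a factor $|\log\ep|$.

For Theorem~\ref{main} we contour the multiple resonances, as in \cite{DLS16}, but at a distance barely larger than $\sqrt\ep$. A simple resonance is crossed by imitating a pendulum with a torque, an idea taken from \cite{DT18}. A quantitative Sard argument makes the crossing work for every resonant potential, however degenerate. For Theorem~\ref{notwist} we choose the homoclinic excursions at random, with probabilities depending on the current angles. The law of the resulting process has bounded density, so that resonances are negligible as in Anosov's averaging theorem \cite{Ano60}. Random itineraries were used in \cite{KZZ15} for a different purpose.

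\begin{remark}
Some things are not achieved. For the paths and Hamiltonians it admits, \cite{DLS16} has error $O(\ep^{1/2})$, and we do not know whether our logarithmic factor can be removed. Without twist we treat only finite paths. The paper \cite{DT18} needs fewer derivatives and allows unperturbed Hamiltonians $h(I,P_1)$. We do not treat couplings that produce a phase shift (see \cite{DZ24}).
\end{remark}

\section{Notation, assumptions and results}

\subsection{The elementary assumptions}
We write $z=(p,q)$, $x=(I,\vp)$ and $\omega=Dh$. Each $q_j$ is a real variable or an angle. The set $\II$ is open and bounded, and we fix a compact set $\II^*\subset\II$.
\begin{itemize}
\item {\bf H1} The functions $h,V_j,Q$ are $C^r$ up to the boundary of their domains, with $r\ge d+20$.
\item {\bf H2} Each $V_j$ has a non-degenerate maximum at $0$, and $P_j$ has a solution $z_j^*(\sigma)$ homoclinic to the origin.
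\end{itemize}
For $\tau\in\R^n$ put $z^*(\tau)=(z_1^*(\tau_1),\dots,z_n^*(\tau_n))$. The variable $z$ ranges over a bounded open set containing the closure of $z^*(\R^n)$.

\subsection{The non-degeneracy assumptions}
On the rotators we assume one of the following.
\begin{itemize}
\item {\bf H3} $\det D^2h\ne0$ on $\II^*$.
\item {\bf H3$'$} As $\rho\to0$, the set of $I$ in a fixed neighborhood of $\II^*$ such that
\[
|k\cdot\omega(I)+l|\le\rho\quad\text{for some }(k,l)\in\Z^{d+1},\ 0<|k|\le|\log\rho|^3,
\]
has Lebesgue measure $o(1/|\log\rho|)$.
\end{itemize}
Condition {\bf H3$'$} holds whenever the sets $\{|k\cdot\omega+l|\le\rho\}$ have measure $O(|k|^b\rho^a)$ for some $a,b>0$. So it follows from {\bf H3}. It also holds if $\omega$ is constant and Diophantine. Finally, it holds if $\II$ is connected, $h$ is analytic and $\omega(\II)$ lies in no affine hyperplane (R\"ussmann's condition \cite{Rus01}).

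The Melnikov potential is
\begin{multline*}
L(\tau,I,\vp)=-\int_{\R}\big[Q(I,\vp+\omega(I)\sigma,z^*(\tau+\sigma),\sigma;0)\\
-Q(I,\vp+\omega(I)\sigma,0,\sigma;0)\big]\,d\sigma,
\end{multline*}
where $\sigma$ is added to each component of $\tau$. Our only assumption on $Q$ says that some homoclinic excursion pushes the actions in any given direction.
\begin{itemize}
\item {\bf M} For every $I\in\II^*$ and every unit vector $e\in\R^d$ there is $(\tau,\vp)$ at which
\[
\partial_\tau L=0,\qquad \det\partial^2_\tau L\ne0,\qquad e\cdot\partial_\vp L>0 .
\]
\end{itemize}
Hypotheses H7 and H8$'$ of \cite{DLS16} imply {\bf M}, because the gradient of the reduced Poincar\'e function covers a neighborhood of $0$ near a non-degenerate critical point. We need no counterpart of their H4, H5 or H6.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
Assume {\bf H1}, {\bf H2}, {\bf H3} and {\bf M}. There are $c_*,\ep_0>0$ with the following property. For every $0<\ep<\ep_0$ and every $c_*$-Lipschitz path $\gamma:\R\to\II^*$, the system \eqref{model} has an orbit such that
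\[
\Big|I(t)-\gamma\Big(\frac{\ep t}{|\log\ep|}\Big)\Big|\le \ep^{1/2}|\log\ep|^{3d+42}\qquad\text{for all }t\in\R .
\]
\end{theorem}

The hypotheses persist on a neighborhood of $\II^*$. Hence, if $\II^*$ is connected, any two points $I_\pm\in\II^*$ are joined, with this error, in time $O(|\log\ep|/\ep)$.

\begin{theorem}\label{notwist}
Assume {\bf H1}, {\bf H2}, {\bf H3$'$} and {\bf M}. There is $c_*>0$ such that, for all $S,\delta>0$, there is $\ep_0>0$ with the following property. For every $0<\ep<\ep_0$ and every $c_*$-Lipschitz path $\gamma:[0,S]\to\II^*$, there is an orbit such that
\[
\Big|I(t)-\gamma\Big(\frac{\ep t}{|\log\ep|}\Big)\Big|\le\delta\qquad\text{for }0\le t\le S|\log\ep|/\ep .
\]
\end{theorem}

Let $\X$ be the space of $C^{r'}$ functions of $(I,\vp,z,t)$, with $r\le r'\le\infty$, or the space of real analytic functions that extend boundedly to a fixed bounded complex neighborhood of the closed domain.

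\begin{theorem}\label{generic}
Assume {\bf H1} and {\bf H2}. The functions $Q(\,\cdot\,;0)$ satisfying {\bf M} form an open and dense subset of $\X$.
\end{theorem}

The order of the speed cannot be improved in general. Indeed, take $h=|I|^2/2$, one standard pendulum, and $Q$ a trigonometric polynomial in $(\vp,t)$ with analytic coefficients. Berti, Biasco and Bolle \cite[Theorem 1.2]{BBB03} show that any fixed change of the actions then takes a time at least $c|\log\ep|/\ep$. The next result shows that the exponent $1/2$ is optimal, and that an assumption like {\bf H3$'$} is needed.

\begin{prop}\label{sharp}
Suppose that $\II^*$ has interior points.
\begin{itemize}
\item[(a)] Assume {\bf H3}. There are $c>0$ and a non-empty $C^1$-open set of $Q$ for which the following holds. For every small $\ep$ there is $I_0\in\II^*$ such that no orbit has $|I(t)-I_0|\le c\sqrt\ep$ for all $t\ge0$.
\item[(b)] Assume that $k\cdot\omega+l$ vanishes on a ball in $\II^*$, for some $(k,l)\in\Z^{d+1}$ with $k\neq0$. Then the conclusion of Theorem~\ref{notwist} fails for a non-empty $C^1$-open set of $Q$. If $d\ge2$, some segment cannot be followed at any speed.
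\end{itemize}
\end{prop}

By Theorem~\ref{generic}, these open sets contain perturbations satisfying {\bf M}.

\section{Proof of Theorems~\ref{main} and \ref{notwist}}

From now on $\ep$ is small. The positive constants $c,C$, and those implied by $O(\cdot)$, do not depend on $\ep$, on the path, or on the resonance under consideration.

\subsection{First step: normal hyperbolicity and scattering maps}

A \emph{branch} is a smooth family $\tau_j(x)$ of non-degenerate critical points of $L(\cdot,x)$, defined for $x$ in a closed ball $D_j$. We put $\ell_j(x)=\partial_\vp L(\tau_j(x),x)$.

\begin{lemma}\label{weights}
There are a compact neighborhood $\II'$ of $\II^*$, a number $c_0>0$, finitely many branches, and functions $w_j(x;\xi)\ge0$ defined for $\xi\in\R^d$, $|\xi|\le c_0$, with the following properties. The $w_j$ are Lipschitz in $x$ and smooth in $\vp$, with uniform bounds. Each is supported in a fixed compact subset of the interior of $D_j$, and $\sum_jw_j\le1$. The function $b=\sum_jw_j\ell_j$ satisfies
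\[
\int_{\T^d}b(I,\vp;\xi)\,d\vp=\xi\qquad\text{for }I\in\II'.
\]
\end{lemma}

\begin{proof}
Fix $I_0\in\II^*$. By {\bf M} and the compactness of the sphere, finitely many vectors $\ell_j(I_0,\vp_j)$ positively span $\R^d$. If $\beta_j$ is a narrow bump of integral one at $\vp_j$, the vectors $b_j(I)=\int\beta_j\ell_j\,d\vp$ still positively span at $I_0$. So each signed coordinate vector $\pm e_i$ equals $\sum_j\lambda_jb_j(I_0)$ with all $\lambda_j>0$. Since the $b_j$ span $\R^d$, the $\lambda_j$ extend to positive $C^1$ functions near $I_0$ with $\sum_j\lambda_j(I)b_j(I)=\pm e_i$. A partition of unity in $I$ glues the functions $\lambda_j\beta_j$ into weights $w_j^{i,\pm}$ that give the mean $\pm e_i$. Take $w_j=\sum_{i,\pm}\max(\pm\xi_i,0)\,w_j^{i,\pm}$, and $c_0$ small.
\end{proof}

We shrink $\II'$ so that {\bf H3} or {\bf H3$'$} holds on it. We cut off $h$ and $Q$ in the variable $I$, outside a neighborhood of $\II'$ and of the $D_j$. Then $I$ ranges over $\R^d$ and all bounds are uniform. The orbits we construct stay in the unmodified region.

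Let $F$ be the time-one map from $t=0$. We use the following standard facts. For (a) and (b) see \cite{Fen72,Fen77,HPS77}; for (c) see \cite[Proposition 9.2]{DLS06} and \cite{DLS08,DLS16}. The tangential exponents vanish at $\ep=0$, so all the objects are $C^3$ jointly with $\ep$.

\smallskip
(a) The manifold $\{z=0\}$ persists as an invariant graph $z=O_{C^3}(\ep)$ over $(x,t)$. On it,
\begin{equation}\label{inner}
\dot I=-\ep\,\partial_\vp K(I,\vp,t)+O(\ep^2),\qquad \dot\vp=\omega(I)+O(\ep),
\end{equation}
where $K=Q(I,\vp,0,t;0)$. The time-one map $f$ of \eqref{inner} is $O(\ep)$-close in $C^2$ to $(I,\vp+\omega(I))$. It preserves a volume of density $1+O(\ep)$.

\smallskip
(b) Straightening the stable and unstable manifolds and their strong foliations gives local coordinates $\zeta=(x,u,v)$, with $u,v\in\R^n$ and $x=(I,\vp)+O(\ep)$, in which
\[
F(\zeta)=\big(f(x)+R(\zeta),\ A^u(\zeta)u,\ A^s(\zeta)v\big).
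\]
Here $R=0$ when $u=0$ or $v=0$. Moreover $\|(A^u)^{-1}\|,\|A^s\|\le\lambda<1$ for $|u|,|v|\le\varrho$, where $\varrho$ is as small as we wish.

\smallskip
(c) Each branch yields a scattering map $s_j$ on $D_j$, with
\begin{equation}\label{scat}
s_j=\Id+O_{C^1}(\ep),\qquad I\circ s_j-I=\ep\,\ell_j+O(\ep^2).
\end{equation}
More precisely, fix a large $m_0$ and write $F^{2m_0}(x,u,v)=(x',u',v')$. For $x\in D_j$ there are $u^*,v^*$ of norm less than $\varrho/2$ such that
\[
F^{2m_0}(f^{-m_0}x,u^*,0)=(f^{m_0}s_j(x),0,v^*).
\]
At this point $\|(\partial u'/\partial u)^{-1}\|\le C/\ep$. This is Melnikov's formula: to first order, $u'|_{v=0}$ is $\ep\,\partial_\tau L$ multiplied by an invertible matrix.

\smallskip
Fix $\lambda_1\in(\lambda,1)$, and put
\[
N=\lceil C_0|\log\ep|\rceil,\qquad\text{with $C_0$ such that }\lambda_1^{N/2}\le\ep^{20}.
\]
In the norm $|\delta\vp|+N|\delta I|$ the maps $f^{\pm1}$ are $(1+C/N)$-Lipschitz. Hence a product of at most $4N$ of their derivatives has norm $O(N)$.

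Choose compact sets $D_j'\subset\operatorname{int}D_j$ whose interiors contain the supports of the $w_j$. Choose cutoffs $\chi_j$ supported in $D_j$ and equal to $1$ near $D'_j$. Multiplying $s_j-\Id$ and $\ell_j$ by $\chi_j$, we extend $s_j$ to a global diffeomorphism satisfying \eqref{scat}.

\subsection{Second step: shadowing with logarithmic transition times}

We use two kinds of \emph{letters} $a$, each with a duration $|a|$ and a map $g_a$. A \emph{free letter} has $2N\le|a|\le4N$ and $g_a=f^{|a|}$. The \emph{kick} $j$ has $|a|=2N$ and $g_a=f^N\circ s_j\circ f^N$. The maps $g_a^{\pm1}$ have Lipschitz constant $O(N)$ and Jacobian $1+O(\ep)$.

The next lemma is a version of Shilnikov's cross form \cite{Shi67}, which is used for shadowing in \cite{GT17}. We prove it because the uniformity in $\ep$ matters.

\begin{lemma}\label{cross}
For each letter $a$ there is a map $(E^x,E^u,E^v)$, of $C^1$ norm at most $\ep^{10}$, defined for all $x$ and $|v|,|\bar u|\le\varrho$, with the following property. If
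\begin{equation}\label{rel}
\bar x=g_a(x)+E^x(x,v,\bar u),\qquad u=E^u(x,v,\bar u),\qquad \bar v=E^v(x,v,\bar u),
\end{equation}
and if $\chi_j(f^Nx)=1$ when $a$ is the kick $j$, then $F^{|a|}(x,u,v)=(\bar x,\bar u,\bar v)$.
\end{lemma}

\begin{proof}
\emph{The local passage.} Let $N/2\le m\le4N$ and prescribe $x_0,v_0,u_m$. Consider the sequences $(\zeta_k)_{0\le k\le m}$ with $|u_k|\le\varrho\lambda^{m-k}$ and $|v_k|\le\varrho\lambda^k$, with the distance
\[
\max_k\big(|\Delta x_k|+\lambda_1^{k-m}|\Delta u_k|+\lambda_1^{-k}|\Delta v_k|\big).
\]
Orbits with the given data are the fixed points of the map
\begin{gather*}
\hat v_k=A^s(\zeta_{k-1})\cdots A^s(\zeta_0)v_0,\qquad
\hat u_k=A^u(\zeta_k)^{-1}\cdots A^u(\zeta_{m-1})^{-1}u_m,\\
\hat x_0=x_0,\qquad \hat x_{k+1}=f(\hat x_k)+R(\zeta_k).
\end{gather*}
The first two components have Lipschitz constant $O(\varrho)$, because $k(\lambda/\lambda_1)^k$ is bounded. Since
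\[
|\Delta R|\le C(|u||v||\Delta x|+|v||\Delta u|+|u||\Delta v|),
\]
each $R(\zeta_k)$ has Lipschitz constant $O(\lambda_1^m)$, and so $\hat x$ has $O(N^2\lambda_1^m)$. Thus the map is a contraction, and its fixed point has derivative $O(N)$ with respect to the data. Consequently $u_0$, $v_m$ and each $R(\zeta_k)$ are $O(N\lambda_1^m)$ in $C^1$. Summing the errors along the iterates of $f$, which is $C^2$, shows that $x_m-f^m(x_0)$ is $O(N^5\lambda_1^m)$ in $C^1$. These bounds are less than $\ep^{19}$, which settles the free letters.

\emph{The excursion.} By (c) and the implicit function theorem, for $|v|,|u'|\le\ep^3$ the map $F^{2m_0}$ can be written near the homoclinic points as $(x',u,v')=\Gamma(x,v,u')$. The first derivatives of $\Gamma$ are $O(\ep^{-1})$ and the second ones are $O(\ep^{-3})$.

Put $m=N-m_0$. We look for $\zeta^1=F^m\zeta$, $\zeta^2=F^{2m_0}\zeta^1$ and $\bar\zeta=F^m\zeta^2$. The local passage gives $x^1,v^1$ in terms of $(x,v,u^1)$, and $u^2$ in terms of $(x^2,v^2,\bar u)$. The remaining equation is
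\[
(x^2,u^1,v^2)=\Gamma(x^1,v^1,u^2).
\]
Its right side is a contraction in $(x^2,u^1,v^2)$, with constant $O(\ep^{18})$. The solution is $\ep^{15}$-close in $C^1$ to $\Gamma(f^mx,0,0)$, whose first component is $f^{m_0}s_jf^N(x)$. The local passage now gives $u,\bar v,\bar x$ in the form \eqref{rel}. We extend the remainders by multiplying them by $\chi_j(f^Nx)$.
\end{proof}

A \emph{chain} of a word $a_0\dots a_{M-1}$ is a sequence $\zeta_0,\dots,\zeta_M$ in which each pair $\zeta_m,\zeta_{m+1}$ satisfies \eqref{rel} for $a_m$. Note that $|u_m|\le\ep^{10}$ for $m<M$ and $|v_m|\le\ep^{10}$ for $m>0$.

\begin{lemma}\label{chains}
Let $0\le i\le M$. The data $x_i,v_0,u_M$ determine a unique chain, which depends on them in a $C^1$ way. Two chains of the same word satisfy
\begin{equation}\label{weighted}
\max_m\ep^{|m-i|}|\Delta\zeta_m|\le2\big(|\Delta x_i|+\ep^i|\Delta v_0|+\ep^{M-i}|\Delta u_M|\big).
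\end{equation}
\end{lemma}

\begin{proof}
Lift $x$ to $\R^{2d}$. Use \eqref{rel} to express every $u_m$ and $v_{m+1}$, and to express $x_{m+1}$ for $m\ge i$. For $m<i$ write instead $x_m=g_{a_m}^{-1}(x_{m+1}-E^x)$. This is a fixed point problem whose Lipschitz constant, in the norm on the left of \eqref{weighted}, is $O(N\ep)$.
\end{proof}

Given $y_0$, let $y_m$ be the last $x$-coordinate of the chain of $a_0\dots a_{m-1}$ with data $x_0=y_0$ and $v_0=u_m=0$. We call $(y_m)$ the \emph{pseudo-orbit}. Since $y_m$ depends only on the first $m$ letters, we may choose $a_m$ after seeing $y_m$. A kick $a_m=j$ is \emph{admissible} if $f^Ny_m\in D_j'$.

\begin{prop}\label{shadow}
Consider the chains of $a_0\dots a_{M-1}$ with $v_0=u_M=0$, and let $y_0=x_0$.
\begin{itemize}
\item[(i)] $|x_m-y_m|\le2\ep^{10}$ and $y_{m+1}=g_{a_m}(y_m)+O(\ep^9)$.
\item[(ii)] If all the kicks are admissible, the chain lies on an orbit of \eqref{model}. During the $m$-th letter the actions of this orbit are within $O(\ep N)$ of those of $y_m$.
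\item[(iii)] $x_m$ is within $2\ep^{10}$ of a point $y_m'$ that depends only on $x_M$ and $a_m,\dots,a_{M-1}$.
\item[(iv)] The map $x_0\mapsto x_M=y_M$ is a diffeomorphism with Jacobian $(1+O(\ep))^M$.
\end{itemize}
\end{prop}

\begin{proof}
A piece of a chain is a chain. For (i), apply \eqref{weighted} on $[0,m]$ with $i=0$; only the datum $u_m$ differs. Part (ii) follows from (i), Lemma~\ref{cross} and $\dot I=O(\ep)$. For (iii), define $y'_m$ by the chain on $[m,M]$ with the given $x_M$ and $v_m=u_M=0$, and apply \eqref{weighted} with base index $M$. Finally, each $x_m$ parameterizes these chains, so $x_m\mapsto x_{m+1}$ is a diffeomorphism. By \eqref{rel} and \eqref{weighted} with $i=m$, its derivative is $Dg_{a_m}+O(\ep^9)$. This gives (iv).
\end{proof}

It is therefore enough to construct pseudo-orbits with admissible kicks.

\subsection{The effect of a block of letters}

A \emph{block} is a run of letters of total duration $T$, where $N^2\le T\le\ep^{-1/2}$. Let it start at $(I_0,\vp_0)$, put $\omega_0=\omega(I_0)$, and let the maps $s_{j_i}$ be applied at the times $t_i$, counted from its start. By \eqref{inner}, \eqref{scat} and Proposition~\ref{shadow}(i), throughout the block
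\begin{equation}\label{linear}
I=I_0+O(\ep T),\qquad \vp=\vp_0+\omega_0t+O(\ep T^2).
\end{equation}
Hence the total change of the actions is
\begin{equation}\label{block}
\Delta I=-\ep\int_0^T\!\partial_\vp K(I_0,\vp_0+\omega_0t,t)\,dt+\ep\sum_i\ell_{j_i}(I_0,\vp_0+\omega_0t_i)+O(\ep^2T^3).
\end{equation}
We will always have $\ep T^2\to0$. By \eqref{linear}, a kick is then admissible if $(I_0,\vp_0+\omega_0t_i)$ is $o(1)$-close to the support of $w_{j_i}$.

We will use two simple facts repeatedly.

\smallskip
\emph{Averaging.} By {\bf H1}, the Fourier coefficients $\hat g$ of $\partial_\vp K(I,\cdot,\cdot)$ and of $b(I,\cdot\,;\xi)$ satisfy
\begin{equation}\label{fourier}
\sum|k|^2|\hat g|\le C,\qquad \sum_{|k|>N}|\hat g|\le CN^{-15}.
\end{equation}
A harmonic with $|k\cdot\omega_0+l|\ge\rho$ has average $O(1/(\rho T))$ over $[0,T]$. The same bound holds for the average over integer times if $\operatorname{dist}(k\cdot\omega_0,\Z)\ge\rho$.

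\smallskip
\emph{Scheduling.} From any set of $cT$ integer times in $[0,T]$ we can select $c'T/N$ of them at distance at least $4N$ from each other and from the ends. Any subset of the selected times is the set of kick times of a block of duration $T$, since the gaps can be filled with free letters.

\subsection{Motion in the non-resonant region}\label{sec:nonres}

In Sections \ref{sec:nonres}--\ref{sec:contour} we assume {\bf H3} and write $\kappa=\sqrt\ep$. The map $\omega$ is bi-Lipschitz on balls of a fixed radius, so we can describe the motion by means of the frequencies.

Let $\K$ be the set of primitive vectors $\nu=(k,l)\in\Z^{d+1}$, taken up to sign, with $0<|k|\le N$ and $|l|\le(2+\sup|\omega|)N$. Thus $\#\K\le CN^{d+1}$. Put $\Omega_\nu(\omega)=k\cdot\omega+l$. Every divisor with $0<|k|\le N$ is either an integer multiple of some $\Omega_\nu$ or at least $1$ in modulus.

\begin{lemma}\label{steer}
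There is $c_1>0$ with the following property. Let $X(t)$ move with speed at most $c_1\ep/N$ in the set where $|\Omega_\nu|\ge2\kappa N^3$ for all $\nu\in\K$. If initially $|\omega-X|\le\kappa$, we can choose admissible blocks so that $|\omega-X|\le\kappa$ at the end of each of them, as long as $I\in\II'$.
\end{lemma}

\begin{proof}
Take $T=\lfloor1/(\kappa N)\rfloor$ and put $\alpha=\ep T/N\le\kappa N^{-2}$. At the start of a block all $|\Omega_\nu|\ge\kappa N^3$. By averaging, the integral term and the remainder in \eqref{block} are $O(\ep TN^{-2})=O(\alpha/N)$.

Let $e$ be a unit vector and $e'$ the unit vector along $D^2h(I_0)e$. The function $e'\cdot b(I_0,\cdot\,;c_0e')$ is bounded. Its average along $\vp_0+\omega_0t$ over the integer times of the block is $c_0+O(N^{-2})$. So it exceeds $c_0/2$ at $cT$ of these times. At each of them, since $\sum w_j\le1$, some $j$ has $w_j>0$ and $e'\cdot\ell_j\ge c_0/2$. Scheduling these kicks, we obtain
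\[
e\cdot\Delta\omega\ge2c_1\alpha,\qquad|\Delta\omega|\le C\alpha
\]
for a suitable $c_1>0$.

Choose $e$ along $D=X-\omega$. After the block, $|D|^2$ has become at most $|D|^2-2c_1\alpha|D|+C\alpha^2$. This is at most $|D|^2$ if $|D|\ge\kappa/2$, and at most $\kappa^2$ otherwise.
\end{proof}

\subsection{Crossing a simple resonance}

\begin{lemma}\label{crossing}
Suppose that the pseudo-orbit is at a point with action $I_*\in\II'$ where, for some $\nu\in\K$,
\[
2\kappa N^3\le|\Omega_\nu|\le4\kappa N^3,\qquad |\Omega_{\nu'}|\ge2\kappa N^{33}\quad\text{for all other }\nu'\in\K .
\]
Then there is an admissible word, of duration at most $CN^8/\kappa$, that changes $\Omega_\nu$ into $-\Omega_\nu+O(\kappa)$. Meanwhile $I$ moves by at most $C\kappa N^8$.
\end{lemma}

\begin{proof}
The last assertion follows from the bound on the duration. Write $\nu=(k,l)$, with the sign chosen so that initially $\Omega_\nu<0$. We use blocks of duration $T=\lfloor N^{-18}/\kappa\rfloor$ and the rescaled time $\kappa t$, in which a block lasts $\Delta=\kappa T\approx N^{-18}$. Let $\theta_i\in\R$ and $Y_i$ be the values of $k\cdot\vp+lt$ and $\Omega_\nu/\kappa$ after $i$ blocks.

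\smallskip
\emph{The equations.} Suppose that $i\Delta\le N^{17/2}$ and $|Y_i|\le5N^3$. Then $|I-I_*|\le C\kappa N^9$, and the other $|\Omega_{\nu'}|$ exceed $\kappa N^{33}$. The harmonics that are not multiples of $\nu$ contribute $O(N^{-15})$ to averages over the block. The resonant phase varies by $O(N^{-15})$ during the block. Put
\[
B=D^2h(I_*),\qquad U(\theta)=(k\cdot Bk)\sum_{m\ne0}\hat K_{m\nu}(I_*)e^{2\pi\mathrm i m\theta}.
\]
Then $\|U\|_{C^2}\le C$, uniformly in $\nu$. From \eqref{linear} and \eqref{block}, using $|k|\le N$, we get
\begin{equation}\label{euler}
\begin{aligned}
\theta_{i+1}&=\theta_i+Y_i\Delta+O(N\Delta^2),\\
Y_{i+1}&=Y_i+\Delta\big({-U'}(\theta_i)+G_i+O(N^{-14})\big),
\end{aligned}
\end{equation}
where $\Delta G_i$ is the sum of $\kappa\,Bk\cdot\ell_j$ over the kicks of the block.

Let $e=Bk/|Bk|$ and $\beta(\vp)=e\cdot b(I_*,\vp;c_0e)$. The average of $\beta$ over the integer times of the block is $\bar\beta(\theta_i)+O(N^{-15})$, where $\bar\beta(\theta)=\sum_m\hat\beta_{mk}e^{2\pi\mathrm i m\theta}$. The function $\bar\beta$ has mean $c_0$ and, by \eqref{fourier}, bounded derivative. So $\bar\beta\ge3c_0/4$ on an interval $J$ of length between $c$ and $1/2$.

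If $\theta_i\in J+\Z$, we find as in Lemma~\ref{steer} a schedule of $cT/N$ admissible kicks. Each of them contributes between $c\kappa$ and $C\kappa N$ to $\Delta G_i$. By using only some of them, we can give $G_i$ any value in $[0,c_2/N]$, for a constant $c_2>0$, up to an error absorbed in $O(N^{-14})$. The value $G_i=0$ is always available.

\smallskip
\emph{The choice of the torque.} Take a smooth bump on $J$ with values in $[0,c_2/N]$, bounded derivative, and integral $\mu$ of order $1/N$. Let $J_1,J_2,\dots$ be the integer translates of $J$ lying to the left of $\theta_0$, numbered from right to left. Let $G(\theta)$ be the bump on $J_2,J_3,\dots$, be $s$ times the bump on $J_1$, and vanish elsewhere. The parameter $s\in[0,1]$ is still free. We use $G_i=G(\theta_i)$ and put
\[
U_1(\theta)=U(\theta)+\int_\theta^{\theta_0}G,\qquad \mathcal E_i=\tfrac12Y_i^2+U_1(\theta_i).
\]
The initial energy $\mathcal E_0$ is of order $N^6$ and does not depend on $s$.

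Let $M_0\ge1$ bound $|U_1''|$, and set $\sigma=\mu/10$ and $\eta=\sigma^2/M_0$. Thus $\eta$ is of order $N^{-2}$. We claim that $s$ can be chosen so that
\begin{equation}\label{sard}
\theta\le\theta_0,\quad|U_1(\theta)-\mathcal E_0|\le\eta\quad\Longrightarrow\quad|U_1'(\theta)|>\sigma .
\end{equation}
Only points $\theta\le\theta_0-2$ matter, since $U_1$ is bounded on $[\theta_0-2,\theta_0]$. At these points $U_1=\tilde U+s\mu$, where $\tilde U$ is independent of $s$ and $\tilde U(\theta-1)=\tilde U(\theta)+\mu$. Cover one period by at most $2M_0/\sigma$ intervals of length $\sigma/M_0$. If one of them contains a point with $|\tilde U'|\le\sigma$, its image under $\tilde U$ has length at most $2\eta$. The $\eta$-neighborhoods of these images have total length at most $8\sigma<\mu$. As $s$ varies, $\mathcal E_0-s\mu$ takes all values modulo $\mu$, so it can be kept out of them. This proves the claim.

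\smallskip
\emph{The motion.} By \eqref{euler}, $\mathcal E_{i+1}-\mathcal E_i=O(N^{-11}\Delta)$. Hence $|\mathcal E_i-\mathcal E_0|\le\eta/2$ for $i\Delta\le N^{17/2}$. Since $U_1\ge-C$, this also maintains the bound $|Y_i|\le5N^3$.

Let $\theta^+$ be the largest $\theta<\theta_0$ with $U_1(\theta)=\mathcal E_0-\eta$. Then $\theta_0-\theta^+\le CN^7$. By \eqref{sard} there is an interval $[\theta^-,\theta^+]$ on which $U_1'<-\sigma$, with $U_1(\theta^-)=\mathcal E_0+\eta$. The sequence $\theta_i$ cannot enter the part of this interval where $U_1>\mathcal E_0+\eta/2$. It cannot jump over that part either, since its length is at least $c\eta$ and the steps are $O(N^{-15})$.

On $(\theta^+,\theta_0]$ we have $|Y_i|\ge\sqrt\eta\ge c/N$. There $Y_i$ keeps its sign, and $\theta_i$ moves in the corresponding direction with speed at least $\sqrt\eta/2$. So $\theta_i$ reaches $[\theta^-,\theta^+]$ in rescaled time $O(N^8)$. In this interval $|Y_i|\le\sqrt{3\eta}$, and $Y_i$ increases at a rate at least $\sigma/2$. Hence $\theta_i$ leaves it after a rescaled time $O(1)$, to the right and with $Y_i>0$. It passes $\theta_0$ again after a further time $O(N^8)$. At that moment, the estimate of the energy gives $Y_i=|Y_0|+O(1)$.
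\end{proof}

\subsection{Contouring the multiple resonances. Proof of Theorem~\ref{main}}\label{sec:contour}

Put $\delta=\kappa N^{3d+41}$. We call a frequency $P$ \emph{safe} if $|\Omega_\nu(P)|\ge\delta N^{-d-2}$ for all $\nu\in\K$. The points that are not safe fill a fraction $O(1/N)$ of any ball of radius $\delta$.

\begin{lemma}\label{segment}
Let $P$ be safe. Any ball of radius $\delta$, centered within $2\delta$ of $P$, contains a safe point $P'$ such that
\[
|\Omega_\nu(X)|+|\Omega_{\nu'}(X)|\ge\tfrac13\kappa N^{34}
\]
for all $X$ in the segment $[P,P']$ and all distinct $\nu,\nu'\in\K$.
\end{lemma}

\begin{proof}
Write $\nu=(k,l)$ and $\nu'=(k',l')$. If $k$ and $k'$ are parallel, a combination of $\Omega_\nu$ and $\Omega_{\nu'}$ with integer coefficients of modulus at most $N$ is a non-zero integer. Then the sum is at least $1/N$ everywhere.

Otherwise, consider the affine function of $P'$
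\[
\mathcal D=\Omega_\nu(P)\Omega_{\nu'}(P')-\Omega_{\nu'}(P)\Omega_\nu(P').
\]
The distance from $k'$ to $\R k$ is at least $1/N$, so the gradient of $\mathcal D$ has norm at least $\delta N^{-d-3}$. Hence $|\mathcal D|<\delta^2N^{-3d-6}$ only on a fraction $O(N^{-2d-3})$ of the ball. There are $O(N^{2d+2})$ pairs, so some safe $P'$ avoids all these sets. For $X\in[P,P']$,
\[
\mathcal D=\Omega_\nu(X)\,k'\cdot(P'-P)-\Omega_{\nu'}(X)\,k\cdot(P'-P).
\]
Thus $|\mathcal D|\le3N\delta\,(|\Omega_\nu(X)|+|\Omega_{\nu'}(X)|)$, and the result follows.
\end{proof}

Suppose that $\omega$ is within $\kappa$ of $P$, with $I$ at distance $O(\delta)$ from $\II^*$. We show how to bring it within $\kappa$ of $P'$.

By Lemma~\ref{segment}, the part of $[P,P']$ where some $|\Omega_\nu|<3\kappa N^3$ consists of $m\le\#\K$ disjoint intervals. Each belongs to one $\nu$, and $\Omega_\nu$ changes sign across it. Let $X_1,\dots,X_m$ be their initial points, and let $X_{m+1}=P'$. Let $\mathcal C_i$ be the set where all $|\Omega_\nu|\ge2\kappa N^3$ and all $\Omega_\nu$ have the same signs as at $X_i$. It is convex and contains $X_i$. Initially $\omega\in\mathcal C_1$.

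From a point of $\mathcal C_i$ we use Lemma~\ref{steer}, along a straight line, to come within $\kappa$ of $X_i$. If $i\le m$, Lemma~\ref{crossing} then applies. It reverses one $\Omega_\nu$ and changes the others by $O(\kappa N^9)$. So it leads to a point of $\mathcal C_{i+1}$ within $C\kappa N^8$ of $X_i$, and we repeat.

The straight lines have total length at most $3\delta+Cm\kappa N^8\le4\delta$. The crossings take a total time $O(N^{d+9}/\kappa)$. Hence the whole transfer takes a time at most $C_1\delta N/\ep$, for a constant $C_1$, and $\omega$ stays within $C\delta$ of $P$. Afterwards, Lemma~\ref{steer} with a constant target lets us wait near $P'$ as long as we like.

Now let $t_i=2iC_1\delta N/\ep$ for $i\in\Z$, and let $B_i$ be the ball of radius $\delta$ centered at $\omega(\gamma(\ep t_i/|\log\ep|))$. If $c_*$ is small, consecutive centers are within $\delta$ of each other. Fix $i_0\in\mathbb N$, and start at the integer time $\lceil t_{-i_0}\rceil$ from a safe frequency in $B_{-i_0}$. Lemma~\ref{segment} provides successive safe points in the next balls. We transfer to the point in $B_{i+1}$, wait until the first block that ends after $t_{i+1}$, and continue up to $t_{i_0}$. By Proposition~\ref{shadow} there is an orbit with
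\[
|I(t)-\gamma(\ep t/|\log\ep|)|\le C\delta\le\ep^{1/2}|\log\ep|^{3d+42}
\]
for $\lceil t_{-i_0}\rceil\le t\le t_{i_0}$. These orbits lie in a fixed compact set. A limit of them as $i_0\to\infty$ proves Theorem~\ref{main}. \qed

\subsection{Random itineraries. Proof of Theorem~\ref{notwist}}

We may assume that the $2\delta$-neighborhood of $\II^*$ lies in $\II'$. Extend $\gamma$ by a constant beyond $S$. In this section constants may depend on $S$ and $\delta$, except for $c_*$.

We use the kicks and the free letter of duration $2N$. The latter is labeled $j=0$, with $s_0=\Id$, $\ell_0=0$ and $w_0=1-\sum_{j\ge1}w_j$. Each block has $n_0=\lfloor\ep^{-1/4}\rfloor$ letters, so $T=2Nn_0$. In all we need $O(1/\ep)$ letters. To the block starting at time $t$ we assign the vector $\xi$ given by
\[
\ep n_0\,\xi=\gamma\big(\ep(t+T)/|\log\ep|\big)-\gamma\big(\ep t/|\log\ep|\big).
\]
If $c_*$ is small, then $|\xi|\le c_0$.

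Choose $y_0$ uniformly in $\{|I-\gamma(0)|\le\delta/4\}\times\T^d$. Given the past, choose $a_m=j$ with probability $w_j(f^Ny_m;\xi)$. Almost surely all the kicks are admissible.

\begin{lemma}\label{density}
For $M=O(1/\ep)$, the law of $y_M$ has a density bounded by a constant.
\end{lemma}

\begin{proof}
By Proposition~\ref{shadow}(iv), the density at $y$ is at most
\begin{equation}\label{sumwords}
C(1+C\ep)^M\sum_{a_0,\dots,a_{M-1}}\ \prod_{m<M}w_{a_m}(f^Ny_m;\xi),
\end{equation}
where, for each word, $y_0$ is the point that makes $y_M=y$. Since $s_j=\Id+O(\ep)$, parts (i) and (iii) of that proposition give $f^Ny_m=f^{-N}y'_{m+1}+O(\ep)$. Therefore
\[
w_{a_m}(f^Ny_m;\xi)\le w_{a_m}(f^{-N}y'_{m+1};\xi)+C\ep .
\]
The point $y'_{m+1}$ depends only on $y$ and on the letters after $a_m$. So the sum of the right side over $a_m$ is at most $1+C\ep$. Summing first over $a_0$, then over $a_1$, and so on, we bound \eqref{sumwords} by $C(1+C\ep)^{2M}$.
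\end{proof}

Put $\rho=\ep^{1/8}$. Let $\mathcal R$ be the set of $I\in\II'$ with $|k\cdot\omega(I)+l|\le\rho$ for some $(k,l)$ with $0<|k|\le2N^2$. By {\bf H3$'$} its measure is $o(1/N)$. Consider the martingale
\[
Z_M=\ep\sum_{m<M}\big(\ell_{a_m}(f^Ny_m)-b(f^Ny_m;\xi)\big).
\]
It has $O(1/\ep)$ increments of size $O(\ep)$. By Doob's inequality, $\max_M|Z_M|\to0$ in probability.

Take a block that starts with $I_0\in\II'\setminus\mathcal R$. By \eqref{linear} and \eqref{block},
\begin{multline*}
\Delta I-\Delta Z=-\ep\int_0^T\partial_\vp K(I_0,\vp_0+\omega_0t,t)\,dt\\
+\ep\sum_{i=0}^{n_0-1}b\big(I_0,\vp_0+(2i+1)N\omega_0;\xi\big)+O(\ep^2T^3).
\end{multline*}
For $0<|k|\le N$, both $k\cdot\omega_0$ and $2Nk\cdot\omega_0$ are at distance at least $\rho$ from $\Z$. Averaging and Lemma~\ref{weights} then give
\[
\Delta I-\Delta Z=\ep n_0\,\xi+O(\ep TN^{-2}).
\]
There are $O(N/(\ep T))$ blocks, so these errors add up to $O(1/N)$.

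For a block that starts in $\mathcal R$, the same formula holds with the error $O(\ep T)$. By Lemma~\ref{density}, each block starts in $\mathcal R$ with probability $o(1/N)$. So the sum of these errors has expectation
\[
O\big(N/(\ep T)\big)\cdot O(\ep T)\cdot o(1/N)=o(1).
\]

Thus, with probability tending to one, $\max|Z_M|$ and the sum of all these errors are each less than $\delta/8$. In that event, induction on the blocks shows that $I$ stays in $\II'$, and is within $\delta/2$ of $\gamma$ at the end of each block. Proposition~\ref{shadow} gives the required orbit. \qed

\section{Genericity and sharpness}

\subsection{Proof of Theorem~\ref{generic}}

We write $Q$ for $Q(\,\cdot\,;0)$. By the implicit function theorem, the validity of {\bf M} at a pair $(I,e)$ is an open condition on $(I,e,Q)$. Openness follows by compactness. For density we show that {\bf M} holds on a residual set. Maxima and minima of the Melnikov potential are used in a related way in \cite{DZ24}.

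\smallskip
\emph{Separating the pendula.} Let $z_{(j)}(\sigma)$ be the solution in which the $j$-th pendulum follows $z_j^*(\sigma)$ and the others rest at the origin. Put $\tilde\omega=(\omega(I),1)$. For $\psi\in\T^{d+1}$, which stands for $(\vp,t)$, define
\[
\LL_j(I,\psi)=-\int_\R\big[Q(I,\psi+\sigma\tilde\omega,z_{(j)}(\sigma))-Q(I,\psi+\sigma\tilde\omega,0)\big]\,d\sigma .
\]
As $\min_{i\ne j}|\tau_i-\tau_j|\to\infty$,
\begin{equation}\label{separate}
L(\tau,I,\vp)-\sum_j\LL_j\big(I,(\vp,0)-\tau_j\tilde\omega\big)\to0\quad\text{in $C^2$ with respect to }(\tau,\vp).
\end{equation}
Indeed, the integrand of the difference, and its derivatives, are bounded by $C\sum_{i\ne j}e^{-c|\tau_i+\sigma|-c|\tau_j+\sigma|}$.

For fixed $I$, the linear map $Q\mapsto(\LL_1,\dots,\LL_n)$ from $\X$ to $C^2(\T^{d+1})^n$ has dense range. To see this, take $Q=-\chi(z)g(\psi)$, where $\chi$ is a bump at $z_{(j)}(0)$ with $\int\chi(z_{(j)}(\sigma))\,d\sigma=1$. As the bump concentrates, $\LL_j\to g$, while the other $\LL_i$ vanish. Such $Q$ can be approximated in $C^3$ by elements of $\X$. It follows that the $2$-jets of the $\LL_j$ at finitely many distinct points can be prescribed arbitrarily.

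\smallskip
\emph{Two generic properties.} We use the following form of the transversality theorem. Let $\Lambda_y:\X\to\R^m$ be a $C^1$ family of surjective linear maps, where $y$ ranges over a compact subset of a manifold of dimension less than $m$. Then the set of $Q$ with $\Lambda_yQ\ne0$ for all $y$ is open and dense. For density, choose a finite dimensional space $E$ on which all the $\Lambda_y$ are surjective. Locally, $\{(y,Q'):\ Q'\in E,\ \Lambda_y(Q+Q')=0\}$ is a manifold of dimension less than $\dim E$, so its projection to $E$ has measure zero.

Consider the parameters $I\in\II^*$, a unit vector $e$, and $\psi_1,\dots,\psi_n\in\T^{d+1}$. For $|\tau_j|,|s|\le1/4$ put
\[
\Phi_j(\tau_j,s)=\LL_j\big(I,\psi_j+s(e,0)-\tau_j\tilde\omega\big),\qquad\Phi(\tau,s)=\sum_j\Phi_j(\tau_j,s).
\]
Distinct pairs $(\tau_j,s)$ give distinct points of $\T^{d+1}$. For $Q$ in a residual set, the following properties hold for all values of the parameters.
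\begin{itemize}
\item[(G1)] No function $\Phi_j(\cdot,0)$ is constant on an interval.
\item[(G2)] For all but finitely many rational $s$, every critical point of $\Phi(\cdot,s)$ is non-degenerate and has $\partial_s\Phi\ne0$.
\end{itemize}
Indeed, let $m$ exceed the dimension of the parameter space. If (G1) fails, then $\partial_{\tau_j}\Phi_j(\cdot,0)$ vanishes at $m$ distinct rational points, which gives $m$ independent equations. If (G2) fails, there are $m$ distinct rational values of $s$, each with a point $\tau$ at which $\partial_\tau\Phi=0$ and one of $\partial_s\Phi,\partial^2_{\tau_1}\Phi_1,\dots,\partial^2_{\tau_n}\Phi_n$ vanishes. This gives $m(n+1)$ independent equations, with only $mn$ additional unknowns. There are countably many such systems, and the transversality theorem excludes each of them on an open and dense set.

\smallskip
\emph{These properties imply {\bf M}.} Fix $I$ and $e$, and let $\mathcal G$ be the closure of $\R\tilde\omega$ in $\T^{d+1}$. Choose $\vp_0\in\T^d$ and $g_1,\dots,g_n\in\mathcal G$ that maximize $\sum_j\LL_j(I,(\vp_0,0)-g_j)$. Put $\psi_j=(\vp_0,0)-g_j$. Then $\Phi\le\Phi(0,0)$, and each $\Phi_j(\cdot,0)$ has a maximum at $0$. By (G1) there are $\tau_j^-<0<\tau_j^+$ with $\Phi_j(\tau_j^\pm,0)<\Phi_j(0,0)$. So, for $|s|\le s_0$ with $s_0$ small, the maximum $\mathfrak m(s)$ of $\Phi(\cdot,s)$ on $\prod_j[\tau_j^-,\tau_j^+]$ is attained only at interior points.

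We claim that, for some $s$, a maximizer is non-degenerate and has $\partial_s\Phi>0$. If not, by (G2) all the maximizers have $\partial_s\Phi<0$ for a dense set of $s$. The function $\mathfrak m$ is semiconvex, and its right derivative is the largest value of $\partial_s\Phi$ at a maximizer. This derivative is negative on a dense set, so by semiconvexity it is nowhere positive. Hence $\mathfrak m$ is non-increasing and not constant on $[-s_0,0]$. This contradicts $\mathfrak m(-s_0)\le\mathfrak m(0)$, and proves the claim.

Finally, by recurrence there are vectors $\mathbf t\in\R^n$ with $\mathbf t_j\tilde\omega\to g_j$ and $|\mathbf t_i-\mathbf t_j|\to\infty$ for $i\ne j$. By \eqref{separate}, $L(\mathbf t+\tau,I,\vp_0+se)\to\Phi(\tau,s)$ in $C^2$. The non-degenerate critical point just found persists for $L$, with $e\cdot\partial_\vp L>0$. \qed

\subsection{Proof of Proposition~\ref{sharp}}

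Given $(k,l)$ with $k\ne0$, put $\theta=k\cdot\vp+lt$. Let $Q$ be $\mu$-close in $C^1$ to
\[
\frac{\cos2\pi\theta}{2\pi}+\frac{k\cdot I}{|k|^2},
\]
with $\mu$ small. Along every orbit,
\[
\dot I=\ep k\sin2\pi\theta+O(\ep\mu),\qquad\dot\theta=k\cdot\omega(I)+l+\ep(1+O(\mu)).
\]
Suppose that $\Omega/2\le\dot\theta\le2\Omega$ during a time $4/\Omega$. Then $\theta$ crosses an integer translate of $[1/12,5/12]$. This takes a time at least $1/(6\Omega)$, during which $k\cdot\dot I\ge\ep/4$. So $k\cdot I$ varies by at least $\ep/(24\Omega)$.

For (a), note that $\omega$ is an open map, so some resonance $k\cdot\omega+l=0$ meets the interior of $\II^*$. Choose $I_0$ with $k\cdot\omega(I_0)+l=\sqrt\ep$. If $|I(t)-I_0|\le c\sqrt\ep$ for all $t\ge0$, with $c$ small, the above applies with $\Omega=\sqrt\ep$ and gives a contradiction.

For (b), it applies with $\Omega=\ep$ as long as $I$ is in the ball. Hence, for $\delta$ small, no orbit stays for a time $4/\ep$ within $\delta$ of the center of the ball. The same holds for a short segment through the center and orthogonal to $k$. In time $4/\ep$ the components of $I$ orthogonal to $k$ change only by $O(\mu)$, so for small $\mu$ that segment cannot be followed. \qed

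\section{An example}

Let $d$ and $n$ be arbitrary, and consider
\begin{multline*}
H=h(I)+\sum_{j=1}^n\Big(\frac{p_j^2}2+\cos q_j-1\Big)+\ep K(I,\vp,t)\\
+\ep\sum_{j=1}^n(\cos q_j-1)\Big(\cos2\pi t+\sum_{i=1}^d\cos2\pi\vp_i\Big),
\end{multline*}
where $K$ is any $C^r$ function. On the separatrix $1-\cos q_j=2/\cosh^2\sigma$, and so
\[
L=\sum_{j=1}^n\Big(A(1)\cos2\pi\tau_j+\sum_{i=1}^dA(\omega_i)\cos2\pi(\vp_i-\omega_i\tau_j)\Big),
\]
where $A(w)=4\pi^2w/\sinh(\pi^2w)>0$. For every $I$ this function has a non-degenerate maximum at $(\tau,\vp)=(0,0)$. Along the branch of critical points through it, $\partial_\vp L$ covers a neighborhood of $0$. Hence {\bf M} holds on every compact set, for all $h$ and $K$. Theorem~\ref{main} applies to every $h$ with non-degenerate Hessian, convex or not, whatever gaps $K$ opens among the invariant tori.

Now take $d=2$ and $h=I_1^2e^{I_2}$. The frequency $\omega=(2I_1e^{I_2},I_1^2e^{I_2})$ vanishes on the whole line $I_1=0$. This is a double resonance that separates the action space, so it cannot be contoured, and the twist degenerates on it. However, the components of $\omega$ satisfy no affine relation, so {\bf H3$'$} holds. By Theorem~\ref{notwist}, there are orbits that cross this line along any prescribed path, at a speed of order $\ep/|\log\ep|$.

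\end{document}
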